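\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bW}{\overline{\mathcal W}}
\newcommand{\bG}{\overline\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Finitely generated subgroups and spectra of covers]{Finitely generated subgroups of lattices in $\PSL_2\C$ and the spectra of finite covers}
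\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\PSL_2(\C)$ and $\Delta<\Gamma$ a finitely generated subgroup of infinite index. We prove that $\Delta$ is a limit of finite index subgroups $\Gamma_i\ge\Delta$ such that, for every $j$, the $j$th new Laplace eigenvalue of $\Gamma_i\bs\Hy$ tends to the $j$th min-max value of $\Delta\bs\Hy$. Thus a geometrically finite subgroup can be separated in covers whose only new eigenvalues below $1-\varepsilon$ are those that the subgroup forces, with the same multiplicities. This is optimal for every $\Gamma$, $\Delta$ and $j$.
\end{abstract}
\maketitle

\section{Introduction}

A subgroup of infinite index in a lattice is often studied by approximating it with subgroups of finite index. Geometrically, one embeds larger and larger pieces of an infinite cover into finite covers, usually with no control over the rest of those covers. We show that for finitely generated subgroups of lattices in $\PSL_2(\C)$, the rest of the cover can be made invisible to the low spectrum of the Laplacian.

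Say that finite index subgroups $\Gamma_i<\Gamma$ \emph{converge} to $\Delta$ if each contains $\Delta$ and every $\gamma\notin\Delta$ lies in only finitely many of them. For $H<\Gamma$ let $\lambda_1(H)\le\lambda_2(H)\le\cdots$ be the min-max values of the Laplacian on $L^2(H\bs\Hy)$. These are the eigenvalues below the essential spectrum, with multiplicity, followed by the bottom of the essential spectrum. If $H$ has finite index, let $\lambda_j^{\new}(H)$ be the min-max values on the orthogonal complement of the functions lifted from $\Gamma\bs\Hy$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a lattice in $\PSL_2(\C)$ and let $\Delta<\Gamma$ be finitely generated and of infinite index. Then there are finite index subgroups $\Gamma_i$ converging to $\Delta$ such that
$$\lim_{i\to\infty}\lambda_j^{\new}(\Gamma_i)=\lambda_j(\Delta)\qquad\text{for every }j\ge1.$$
\end{thm}

Torsion and parabolic elements are allowed in both groups. Every sequence converging to $\Delta$ satisfies $\limsup\lambda_j^{\new}(\Gamma_i)\le\lambda_j(\Delta)$, so none of these limits can be increased.

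Glasner, Souto and Storm \cite{GSS} proved that $\Delta$ is an intersection of strictly larger subgroups which are open in the pro-normal topology. The work of Agol \cite{Ag} and Wise \cite{Wi} improved this to the pro-finite topology: $\Gamma$ is LERF. That is Theorem \ref{thm:main} without the eigenvalues. Lackenby, Long and Reid \cite{LaLR} used separability to produce covers with poor expansion. In the other direction, Long, Lubotzky and Reid \cite{LoLR} found sequences converging to the trivial group with some uniform spectral gap. Asymptotically optimal gaps were obtained for covers of surfaces by Hide--Magee \cite{HM} and Louder--Magee \cite{LM}, and for flat unitary bundles over closed hyperbolic $3$-manifolds by Magee--Thomas \cite{MT}. The conjecture on covers made in \cite{MT} is the case of Theorem \ref{thm:main} in which $\Delta$ is trivial and $\Gamma\bs\Hy$ is a closed manifold. Our concern is with arbitrary $\Delta$, whose own small eigenvalues must each be reproduced exactly once.

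\begin{cor}
Let $\Delta$ and $\Gamma_i$ be as in Theorem \ref{thm:main}, with $\Delta$ geometrically finite of critical exponent $\delta$. If $\lambda<1$ is not an eigenvalue of $\Delta\bs\Hy$, then for large $i$ the number of new eigenvalues of $\Gamma_i\bs\Hy$ below $\lambda$ equals the number of eigenvalues of $\Delta\bs\Hy$ below $\lambda$. Moreover $\lambda_1^{\new}(\Gamma_i)$ tends to $1$ if $\delta\le1$, and to $\delta(2-\delta)$ otherwise.
\end{cor}
\begin{proof}
The essential spectrum of $\Delta\bs\Hy$ is $[1,\infty)$ by \cite{LP}, and $\lambda_1(\Delta)$ has the stated value by \cite{Su}.
\end{proof}

The proof has two parts. We build a large finite $\Gamma$-set with a nearly optimal gap, in which the surface subgroups of Kahn--Markovic and Kahn--Wright have bounded orbits. We then insert one copy of the core of $\Delta$ by changing the action on a bounded set. The insertion is a variant of the canonical completion of Haglund and Wise \cite{HW}. Quotients with compact walls come from \cite{Ag}, and our norm estimates are modelled on Haagerup's inequality \cite{Haa}. The use of random abelian covers and of semidirect products to build expanders goes back to \cite{BL} and \cite{ALW}.

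\section{Quasiconvex subgroups}\label{sec:qc}

In this section and the next, $\Gamma$ is a group with a finite symmetric generating set $\Sigma\ni1$ and word length $|\cdot|$. Fix a nonzero symmetric function $a\colon\Gamma\to[0,\infty)$ supported in $\Sigma$. Fix compact operators $b(\gamma)$ on a Hilbert space $V$ with $b(\gamma^{-1})=b(\gamma)^*$ and $\|b(\gamma)\|\le a(\gamma)$. Convolution powers are written $a^L,b^L$. For a unitary representation $\pi$ put $\pi(b)=\sum b(\gamma)\otimes\pi(\gamma)$.

The permutation representation of a $\Gamma$-set $Z$ is $\pi_Z$. For $Z_0\subset Z$ let $\rho(Z_0)$ be the norm of the compression of $\pi_Z(a)$ to $\ell^2(Z_0)$. A quotient $G$ of $\Gamma$ is a $\Gamma$-set under left multiplication, and $G^\times=G\setminus\{1\}$ is a $\Gamma$-set under conjugation.

\begin{prop}\label{prop:main}
Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $\cC$ with set of walls (hyperplanes) $\cW$. Let $\Delta<\Gamma$ be quasiconvex, let $B\subset\Gamma/\Delta$ be finite, and suppose
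$$\rho_0>\max\{\rho(\cW),\ \rho(\Gamma^\times),\ \rho((\Gamma/\Delta)\setminus B)\}.$$
Then there are finite index subgroups $\Gamma_i$ converging to $\Delta$ such that
$$|\langle\pi_{\Gamma/\Gamma_i}(b)\xi,\xi\rangle|\le5\rho_0\|\xi\|^2$$
for every $\xi\colon\Gamma/\Gamma_i\to V$ which has mean zero and vanishes on the image of $B$.
\end{prop}

Such a group is virtually special \cite{Ag}. Virtually special hyperbolic groups are linear over $\Z$ and have separable quasiconvex subgroups \cite{HW}, and double cosets of these subgroups are separable \cite{Mi}. In proving the proposition we may therefore assume $\rho_0<\|a\|_1$.

\subsection{Landmarks}
We use three elementary facts.
\begin{itemize}
\item[(R1)] If $f\colon Z_0\to Z_1$ satisfies $f(sz)=sf(z)$ whenever $s\in\Sigma$ and $z,sz\in Z_0$, then $\rho(Z_0)\le\rho(Z_1)$. (Push forward $|\xi|^2$ and apply Cauchy--Schwarz.)
\item[(R2)] The number $\rho(\Gamma/H)$ depends only on the commensurability class of $H$, and equals $\rho(\Gamma)$ if $H$ is amenable. Hence the set of nonempty finite subsets of a $\Gamma$-set $\Omega$ has $\rho\le\rho(\Omega)$.
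\item[(R3)] If every $\Sigma$-path of length $L$ in $Z_0$ lies in $Z_1$ or in $Z_2$, then $\rho(Z_0)^L\le\rho(Z_1)^L+\rho(Z_2)^L$.
\end{itemize}

Let $U_\gamma$, for $|\gamma|\le L$, be contractions of a Hilbert space $\bigoplus_z\cH_z$. We call the indices \emph{states}, and write $z\to_\gamma z'$ if the block of $U_\gamma$ from $\cH_z$ to $\cH_{z'}$ is nonzero. Put $U_L=\sum b^L(\gamma)\otimes U_\gamma$.

\begin{lem}\label{lem:land}
Let $\Omega$ be a $\Gamma$-set and let $\mu_z$ be measures on $\Omega$ of mass at most $1$. Suppose that whenever $U_\gamma\cH_z\ne0$ there is a measure $\mu_{\gamma,z}\le\mu_z$ of mass $\kappa$ with $\gamma\mu_{\gamma,z}\le\mu_{z'}$ for all $z\to_\gamma z'$. Then $\|U_L\|\le\kappa^{-1}\rho(\Omega)^L$.
\end{lem}
\begin{proof}
We have $\kappa U_\gamma=\sum_\omega\int_0^\infty U_\gamma\one[\mu_{\gamma,z}(\omega)>\tau]\,d\tau$. The integrand takes values in the states with $\mu_{z'}(\gamma\omega)>\tau$. Put $\hat\xi(\omega)^2=\sum_z\mu_z(\omega)\|\xi_z\|^2$. By Cauchy--Schwarz,
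$$\kappa|\langle U_L\xi,\eta\rangle|\le\sum_{\gamma,\omega}a^L(\gamma)\hat\xi(\omega)\hat\eta(\gamma\omega)\le\rho(\Omega)^L\|\xi\|\|\eta\|.\qedhere$$
\end{proof}

Usually each state has a \emph{list} of at most $N$ points of $\Omega$. A \emph{landmark} for $(\gamma,z)$ is a point $\omega$ in the list of $z$ such that $\gamma\omega$ is in the list of $z'$ whenever $z\to_\gamma z'$. If landmarks always exist, the lemma gives $\|U_L\|\le N\rho(\Omega)^L$.

\subsection{Dehn filling}
Let $G$ be a quotient of $\Gamma$ which is hyperbolic relative to a finite, possibly empty, family $\cP$ of residually finite subgroups. Let $H<G$ be relatively quasiconvex, with $P\cap gHg^{-1}$ separable in $P$ for all $P\in\cP$ and $g\in G$. A statement holds for \emph{deep fillings} if it holds for $\overline G=G/\langle\!\langle N_P\rangle\!\rangle$ whenever the $N_P\lhd P$ have finite index and lie in suitably chosen finite index subgroups.

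Deep fillings are long and $H$-wide in the sense of Groves and Manning, so \cite[2.1, 2.2, 4.5, 4.7]{GM1} gives the following. The cusped spaces of $G$ and its deep fillings are $\delta$-hyperbolic for a single $\delta$. The image $\overline H$ is relatively quasiconvex with a uniform constant. For deep fillings, any given ball of the cusped space maps isometrically onto a ball, and any given finite subset of $G/H$ injects into $\overline G/\overline H$. We include $\Sigma$ among the generators used to define cusped spaces.

\begin{lem}\label{lem:far}
Let $c>0$, and let $\rho'$ exceed $\rho(G)$ and all $\rho(G/P)$. There is an $r$ with the following property for deep fillings. Let $Z_0$ be a subset of a $\Gamma$-set and $p$ a map from $Z_0$ to the vertices of the cusped space of $\overline G$. If $d(1,p(z))\ge r$ for all $z$, and $d(p(sz),sp(z))\le c$ whenever $s\in\Sigma$ and $z,sz\in Z_0$, then $\rho(Z_0)\le\rho'$.
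\end{lem}
\begin{proof}
Take $L$ large and $r=(c+10)L$. Label each vertex of the cusped space of $G$ by itself if it has depth zero, and by its horoball otherwise. The labels form the $\Gamma$-set $\Omega=G\sqcup\bigsqcup G/P$, and a ball of radius $2\delta$ carries boundedly many labels. Lift the initial segment of length $5L$ of a geodesic $[1,p(z)]$, and list the labels in its $2\delta$-neighborhood. There are $O(L)$ of them.

Suppose a path of length $L$ in $Z_0$ starts at $z$ and spells $\gamma$. Then $d(p(z),\gamma^{-1}p(\gamma z))\le cL$. So the vertex at distance $3L$ along $[1,p(z)]$ is within $2\delta$ of $\gamma^{-1}[1,p(\gamma z)]$, and its label is a landmark. Lemma \ref{lem:land}, with $b=a$, gives $\rho(Z_0)^L\le O(L)\rho(\Omega)^L$.
\end{proof}

Given constants $c,r_0$, let $\rho^\infty(G)$ be the supremum of $\rho(Z_0)$ over all subsets $Z_0$ of $\Gamma$-sets admitting a map $h\colon Z_0\to G$ such that $|h(z)|>r_0$ for all $z$ and
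\begin{equation}\label{eq:two}
|h(sz)^{-1}sh(z)|\le c\qquad(s\in\Sigma,\ z,sz\in Z_0).
\end{equation}

\begin{lem}\label{lem:fill}
Suppose $\rho_0$ exceeds $\rho(G)$ and all $\rho(G/P)$.
\begin{enumerate}
\item There is a finite $B\subset G/H$ such that $\rho((\overline G/\overline H)\setminus\overline B)<\rho_0$ for deep fillings.
\item Each of the inequalities $\rho(G/H)<\rho_0$, $\rho(G^\times)<\rho_0$ and $\rho^\infty(G)<\rho_0$, if true, remains true for deep fillings.
\end{enumerate}
\end{lem}
\begin{proof}
For a coset $z\in\overline G/\overline H$, let $p(z)$ be a vertex nearest to $1$ in the union of the geodesics joining points of $z$. This union is $2\delta$-quasiconvex, so $d(p(sz),sp(z))$ is bounded in terms of $\delta$. By uniform relative quasiconvexity, a bound on $d(1,p(z))$ confines $z$ to the image of a finite subset of $G/H$ that is independent of the filling. Now (1) follows from Lemma \ref{lem:far}.

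For (2), use this $p$, the inclusion of $\overline G^\times$, or $h$, respectively. Choose $\rho'<\rho_0$ larger than all the relevant numbers for $G$, and $L$ with $2\rho'^L<\rho_0^L$. Let $r$ be given by Lemma \ref{lem:far}. For some $r'$ independent of the filling, every path of length $L$ lies in $\{d(1,p)\ge r\}$ or in $\{d(1,p)\le r'\}$. The first set has $\rho\le\rho'$. For deep fillings, the cosets or group elements attached to the second set lift to $G$, compatibly with $\Sigma$ or with \eqref{eq:two}. So it also has $\rho\le\rho'$, by (R1) or the definition of $\rho^\infty$. Apply (R3).
\end{proof}

\subsection{Compact walls}
Return to Proposition \ref{prop:main} and fix a vertex $o\in\cC$. Fix $c$ large in terms of $\cC$ and $\Sigma$. By Lemma \ref{lem:far} with $\cP=\emptyset$, we can fix $r_0$ so that $\rho^\infty(\Gamma)<\rho_0$. Next fix $r_1$, large in terms of all the data so far. By separability of double cosets there is a torsion free normal subgroup $\Gamma^0$ of finite index such that:
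\begin{itemize}
\item[(S1)] distinct vertices, or distinct walls, within distance $r_1$ of any one vertex lie in distinct $\Gamma^0$-orbits;
\item[(S2)] if $w,w'$ are dual to distinct edges at a vertex and a $\Gamma^0$-translate of $w'$ crosses $w$, then $w'$ crosses $w$.
\end{itemize}

\begin{lem}
There is a subgroup $K\le\Gamma^0$, normal in $\Gamma$, such that $\bG=\Gamma/K$ is infinite, hyperbolic and virtually special, wall stabilizers have finite image in $\bG$, and $\rho(\bG)$, $\rho(\bG^\times)$, $\rho^\infty(\bG)$ are less than $\rho_0$.
\end{lem}
\begin{proof}
Let $G$ be a virtually special hyperbolic group and $H$ an infinite quasiconvex subgroup of infinite index. By \cite[Appendix]{Ag}, $G$ is hyperbolic relative to a family $\cP$ of quasiconvex subgroups, each virtually contained in a conjugate of $H$, such that deep fillings decrease the height of $H$. Height zero means that $H$ is finite. Deep fillings are hyperbolic and virtually special by Wise's malnormal special quotient theorem \cite{Wi,AGM}.

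Apply this repeatedly, starting from $\Gamma$, to the images of representatives of the wall stabilizers, one subgroup at a time. Keep the filling kernels in the image of $\Gamma^0$. Since $\rho(G/P)\le\rho(G/H)$, Lemma \ref{lem:fill} preserves the bounds on $\rho(G^\times)$, on $\rho^\infty(G)$, and on $\rho(G/H')$ for the image $H'$ of every wall stabilizer. As $\rho_0<\|a\|_1$, these images keep infinite index.
\end{proof}

Put $\bW=K\bs\cW$, so that $\rho(\bW)=\rho(\bG)$. Let $W(\gamma)$ be the set of walls separating $o$ from $\gamma^{-1}o$. Counting these walls modulo $2$ gives a $\Gamma$-equivariant homomorphism $K\to\mathbb F_2[\bW]$. Let $K'$ be its kernel. Wall stabilizers are finitely generated, so they have finite image in $\Gamma/K'$. By (R2), the conjugation action on $(K/K')\setminus\{1\}$ has $\rho<\rho_0$. The next statement is proved in Section \ref{sec:random}.

\begin{prop}\label{prop:Z}
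Given finite subgroups $A_1,\dots,A_k<\Gamma$ and $r_2>0$, there is a finite $\Gamma$-set $Z$ with points $z_1,\dots,z_k$ such that:
\begin{enumerate}
\item $\pi_Z(b)$ has norm at most $2\rho_0$ on functions of mean zero;
\item for $|\gamma|\le r_2$, we have $\gamma z_i=z_j$ if and only if $i=j$ and $\gamma\in K'A_i$.
\end{enumerate}
\end{prop}

Both $Z$ and its modification come from labellings of walls. For a $\Gamma$-set $X$ put $\cW_X=\Gamma\bs(\cW\times X)$, with elements $[w,x]$. A \emph{labelling} assigns to each $v\in\cW_X$ an element $\sigma_v$ of some group, so that $\sigma_v^2=1$ and $\sigma_{[w,x]}$ commutes with $\sigma_{[w',x]}$ when $w$ crosses $w'$. If an edge path from $o$ to $\gamma^{-1}o$ crosses $w_1,\dots,w_n$, put
$$\alpha(\gamma,x)=\sigma_{[w_n,x]}\cdots\sigma_{[w_1,x]}.$$
This is independent of the path because $\cC$ is simply connected, and $\alpha(\gamma'\gamma,x)=\alpha(\gamma',\gamma x)\alpha(\gamma,x)$. If the labels permute a set $Y$, then $\gamma(x,y)=(\gamma x,\alpha(\gamma,x)y)$ is an action on $X\times Y$.

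\subsection{Proof of Proposition \ref{prop:main}}
By \cite{Hag} there is a convex $\Delta$-invariant, $\Delta$-cocompact subcomplex $N\subset\cC$ containing an arbitrarily large ball about $o$. Let $N^0$ be its vertex set.

\smallskip\noindent\emph{Step 1: an infinite model.}
Take $X=\Gamma/K'$ and identify $[w,gK']$ with $K'g^{-1}w\in K'\bs\cW$. Let $\sigma_v$ move $n\in N^0$ across the edge of $N$ at $n$ dual to a wall in the class $v$, and fix $n$ if there is no such edge. There is at most one such edge by (S1). Suppose $v\ne v'$ have crossing representatives. By (S2) and convexity, edges of $N$ in these classes which share a vertex span a square of $N$. Hence $\sigma_v$ and $\sigma_{v'}$ commute, and we have a labelling.

The resulting action on $X\times N^0$ commutes with the action $\delta(gK',n)=(g\delta^{-1}K',\delta n)$ of $\Delta$. Let $\Theta$ be the quotient $\Gamma$-set, and put $\theta=[K',o]$. If $\gamma^{-1}o\in N$ then $\gamma\theta=[\gamma K',\gamma^{-1}o]$. In particular $\Delta$ fixes $\theta$.

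The trivial labelling gives a second action on the same set, namely
$$\Theta_0=\bigsqcup_{n\in\Delta\bs N^0}\Gamma/K'\Delta_n ,$$
where the vertex stabilizers $\Delta_n$ are finite. The generators act in the same way on $\Theta$ and $\Theta_0$ outside a finite set. Indeed, fix $n$ and $w\in W(s)$. Since wall stabilizers are finite modulo $K'$, there are only finitely many $gK'$ for which $K'g^{-1}w$ contains a wall adjacent to $n$.

Let $\Theta_\infty$ be defined like $\Theta$, with the trivial group in place of $K'$. For $y\in\cC^0$ and $n\in N^0$, let $I(y,n)$ be the set of walls which separate $y$ from $n$ and are dual to an edge of $N$ at $n$. We claim that this set does not change when $y$ crosses a wall $v$ and $n$ is replaced by $\sigma_vn$.

Let $w\in I(y,n)$. If $v=w$, both points cross $w$. If $v\neq w$ and $n$ moves, then $v$ is adjacent to points on both sides of $w$. So $v$ crosses $w$, and $\sigma_vn$ still lies on an edge of $N$ dual to $w$. Since moves are reversible, the claim follows.

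Now $I(y,n)$ is empty exactly when $n$ is the vertex of $N$ nearest to $y$. The map $[g,n]\mapsto gI(g^{-1}o,n)$ is equivariant. Thus $\Theta_\infty$ is the disjoint union of one copy of $\Gamma/\Delta$ and a $\Gamma$-set with $\rho\le\rho(\cW)$.

\smallskip\noindent\emph{Step 2: the norm of the model.}
For $z=[gK',n]\in\Theta$ the vertex $Kgn$ of $K\bs\cC$ is well defined. By cocompactness choose $h(z)\in\bG$ moving $Ko$ to within a bounded distance of it. A generator moves $n$ a bounded distance. These bounds depend only on $\cC$ and $\Sigma$, so \eqref{eq:two} holds by the choice of $c$. Hence $\{|h|>r_0\}$ has $\rho<\rho_0$.

Every $\Sigma$-edge of $\Theta$ lies in this set or in $\Theta_1=\{|h|\le r_0+c+1\}$. For $z\in\Theta_1$, condition (S1) gives a unique $g'\in gK$ with $g'n$ close to $o$. Put $k(z)=g'g^{-1}K'\in K/K'$. If also $sz\in\Theta_1$, its representative is $sg'$, so $k(sz)=sk(z)s^{-1}$. By (R1), the part of $\Theta_1$ where $k\ne1$ has $\rho<\rho_0$.

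On the part where $k=1$, the map $z\mapsto[g',n]\in\Theta_\infty$ is injective. It commutes with generators by (S1), since all the walls involved are near $o$. It sends $\gamma\theta$ to $\gamma\Delta$ when $\gamma^{-1}o\in N$. So an arbitrarily large ball of $\Gamma/\Delta$, which we take to contain $B$, embeds in $\Theta$ around $\theta$. By Step 1 and (R3),
$$\rho(\Theta\setminus B)\le2\rho_0.$$
Also $\rho(\Theta_0)\le\rho(\bG)<\rho_0$.

\smallskip\noindent\emph{Step 3: insertion.}
Let $\Xi$ be a finite set containing $\theta$, $B$, and every point where some generator acts differently in $\Theta$ and $\Theta_0$. Edges on which the actions differ have both ends in $\Xi$. So the $l$-neighborhood $\Xi_l$ is the same for both actions. Take $l$ arbitrarily large, exceeding the lengths of defining relators of $\Gamma$ and of generators of $\Delta$.

Proposition \ref{prop:Z} embeds $\Xi_{2l}\subset\Theta_0$ in a finite $\Gamma$-set $Z$, compatibly with the generators. Redefine the generators on $\Xi\subset Z$ so that they act as in $\Theta$. A word of length at most $l$ now acts on $\Xi_l$ as in $\Theta$, and on all other points as before. Thus we have a new action of $\Gamma$. The stabilizer of $\theta$ contains $\Delta$, and converges to $\Delta$ as $N$ and $l$ grow.

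Let $\xi$ have mean zero on the orbit of $\theta$ and vanish on $B$, and extend it by zero. The old and new values of $\langle\pi(b)\xi,\xi\rangle$ differ only through edges in $\Xi$. The new value therefore has modulus at most $(2\rho_0+\rho(\Theta_0)+\rho(\Theta\setminus B))\|\xi\|^2\le5\rho_0\|\xi\|^2$. \qed

\section{Random permutation actions}\label{sec:random}

We now prove Proposition \ref{prop:Z}. Put $\rho_i=(1+i/10)\rho_0$. By compressing $b$ to a large finite dimensional subspace, it suffices to treat $\dim V<\infty$ and obtain the bound $\rho_4$.

Fix a finite set $\cW_0\subset\cW$ which meets every orbit and contains $W(s)$ for all $s\in\Sigma$. Put $C_0=|\cW_0|$. For $w$ in $\cW$ or $\bW$, let $|w|$ be the least $|\gamma|$ such that $w$ is represented in $\gamma\cW_0$. Then $W(\gamma)$ has at most $C_0|\gamma|$ elements, each with $|w|\le|\gamma|$.

\begin{lem}\label{lem:marks}
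There is a constant $C\ge1$, independent of $K$ and $L$, with the following property. Assume that the walls with $|w|\le2L$ inject into $\bW$. Let $U_\gamma$ be contractions as in Lemma \ref{lem:land} and let $D>2L$. Suppose that there are functions $d_z\colon\bW\to[0,D]$ such that
\begin{itemize}
\item[(M1)] $d_z(w)<D$ for at most $2^{D/(2L)-1}$ walls $w$;
\item[(M2)] if $z\to_\gamma z'$ and $w\notin W(\gamma)$, then $|d_{z'}(\gamma w)-d_z(w)|\le2L$;
\item[(M3)] if $z\to_\gamma z'$ and $w\in W(\gamma)$, then $d_z(w)\le2L$ or $d_{z'}(\gamma w)\le2L$.
\end{itemize}
Then $\|U_L\|\le CL\rho_0^L$.
\end{lem}
\begin{proof}
Give $w$ the weight $2^{-d_z(w)/(2L)}$ if $d_z(w)<D$, and zero otherwise. Let $m_z$ be the total weight and put $A=C_0L+1$. The walls in $W(\gamma)$ and those with $d_z\ge D-2L$ weigh at most $A$ together. Under $z\to_\gamma z'$ every other weight changes by a factor of at most $2$. The same holds in reverse, so $m_{z'}\le2m_z+A$. On the source states with $m_z\ge2A$, Lemma \ref{lem:land} therefore applies to the normalized weights with $\kappa=1/10$.

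For the other sources we have $m_z,m_{z'}\le5A$. Call $w\in\cW$ \emph{marked} in $z$ if $|w|\le2L$ and $d_z(w)\le2L$. These states have at most $10A$ marked walls. Choose $\delta$ so that edge geodesics of $\cC$ with the same endpoints stay $\delta$-close. Let $C_1$ exceed twice the maximal number of wall carriers within distance $\delta$ of a vertex.

Cut a geodesic from $o$ to $o'=\gamma^{-1}o$ into segments of length $C_1$ and a shorter remainder. The $i$th segment crosses a wall $w_i$ whose carrier is farther than $\delta$ from both ends of the segment. The projection of $o$ to this carrier lies on a geodesic from $o$ to the crossing, and that geodesic then stays in the carrier. So the projection is within $C_1$ of the crossing. The same holds for the projection of $o'$.

List the vertices within $5C_1$ of $o$ or of the projection of $o$ to the carrier of a marked wall. There are $O(L)$ of them. Let $\omega$ be the projection of $o$ to the carrier of the last $w_i$ marked in $z$, or $o$ if there is none. The next wall $w_{i+1}$, if it exists, has its $\gamma$-translate marked in $z'$ by (M3). If it does not exist, $\omega$ is within $5C_1$ of $o'$. Thus $\omega$ is a landmark in $\cC^0$, and $\rho(\cC^0)=\rho(\Gamma)<\rho_0$.
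\end{proof}

Fix $L$ with $4CL\rho_0^L<\rho_1^L$. It is independent of $K$, so we may assume that $r_1$ was chosen large enough for the lemma to apply.

\subsection{The base}
Embed $\bG$ in a general linear group over $\Z$, and let $X$ be its image modulo a large prime $p$. Put $\nu=\log p$. Then $\log|X|=O(\nu)$, and nontrivial elements of $\bG$ with trivial image have length at least a constant times $\nu$. All asymptotics below are for $p\to\infty$. Set
$$T=\lceil\nu^2\rceil,\qquad D=L\lceil\sqrt\nu\rceil,\qquad R=\lceil\nu^4\rceil,\qquad\beta=2^{R^2},\qquad n=C_0R.$$
Since wall stabilizers in $\bG$ are finite, there is a constant $C_K$ such that, for $w,w'\in\bW$,
\begin{equation}\label{eq:vis}
[w,x]=[w',x']\ \Longrightarrow\ (w',x')=\gamma(w,x)\text{ for some }|\gamma|\le|w|+|w'|+C_K.
\end{equation}
In particular $w\mapsto[w,x]$ is injective on $\{|w|\le10D\}\subset\bW$.

Say that $x$ \emph{sees} $[w,x]$ within $r$ if $|w|\le r$. Two elements of $\cW_X$ are \emph{$r$-close} if some point sees both within $r$. For fixed $r$ this relation has bounded degree, by \eqref{eq:vis}. Fix $r\ge L$ so large that $[w,x]$ and $[w',x]$ are $r$-close whenever $w$ crosses $w'$, and that $r\ge r_2+|g|$ for all $g\in\bigcup A_i$. Put $r'=4r+C_K$. A tuple in $X$ is \emph{spread} if its points are pairwise more than $3D$ apart in the Schreier graph.

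\begin{lem}\label{lem:U}
There is a set $\cU\subset\cW_X$ with the following properties, where $\cA$ denotes the set of elements not $r$-close to any element of $\cU$.
\begin{enumerate}
\item No two distinct elements of $\cU$ are $r'$-close.
\item Some $x_*\in X$ sees only elements of $\cA$ within $r$.
\item For each spread tuple $(x_1,\dots,x_T)$, only $O(T)$ walls $w\in\bW$ with $|w|<D$ are \emph{uncovered}, meaning that $[w,x_j]\notin\cU$ for all $j\le T$.
\end{enumerate}
\end{lem}
\begin{proof}
Select elements independently with a small constant probability, and keep those not $r'$-close to another selected element. Then (1) holds, and (2) holds with probability at least $1/2$. Each event $v\in\cU$ has probability at least a constant $\eta>0$, and depends only on the elements $r'$-close to $v$.

By \eqref{eq:vis}, among a sufficiently large constant times $T$ walls with $|w|<D$, we can find $w_1,\dots,w_T$ for which the $T^2$ events $[w_i,x_j]\in\cU$ are independent. There are $e^{O(\nu T)}$ choices of these walls and points. So (3) fails with probability at most $e^{O(\nu T)}(1-\eta)^{T^2}=o(1)$.
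\end{proof}

\subsection{The fiber}
Let $Y=\mathbb F_2^{R^5}$. Write $J$ for the projection of $\ell^2(Y)$ onto the constants and $\ell^2_0(Y)$ for its kernel. By Hoeffding's inequality and a union bound, there is a set $E\subset Y$ of size $\beta$ on which every nontrivial character has mean of modulus at most $\beta^{-1/3}$.

Take a similar subset of $\mathbb F_2^{R^5-R^2}$, and identify the set $Y$ with the edges of the associated bipartite Cayley graph. This gives two partitions of $Y$ into \emph{blocks} of size $\beta$. Blocks from different partitions share at most one point, and the two averaging projections satisfy $\|J_1J_2-J\|\le\beta^{-1/3}$. Let $\cG$ be the graph joining points in a common block.

Let $\varsigma$ be a uniformly random permutation on each block of the first partition. Let $\iota$ be a uniformly random perfect matching on each block of the second. This gives one independent \emph{variable} per block. The involution $\sigma=\varsigma^{-1}\iota\varsigma$ has no fixed points, and moves points a distance at most $3$ in $\cG$. The indicator $\one[\sigma y=y']$ is a sum of functions of three variables, whose blocks are within distance $2$ of $y$. Since $\iota$ joins different blocks of the first partition,
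\begin{equation}\label{eq:mean}
\mathbb E\sigma=J_1\frac{\beta J_2-1}{\beta-1}J_1,\qquad\text{so}\qquad\|\mathbb E\sigma-J\|\le\beta^{-1/3}.
\end{equation}

Let $\cG_0$ be the Cayley graph of $(Y,E)$ without loops, with edges of color $0$.

\begin{lem}
There are copies $\cG_u$ of $\cG$ on $Y$, one of each color $u\in\cU$, such that every simple cycle of length at most $30n$ in the multigraph $\cG_0\cup\bigcup_u\cG_u$ is monochromatic.
\end{lem}
\begin{proof}
Place all the graphs, including $\cG_0$, by independent uniform permutations. A forbidden cycle consists of $k$ monochromatic arcs, with $2\le k\le30n$. Their endpoints prescribe $2k$ values of the permutations. This is an event of probability at most $(2/|Y|)^{2k}$. At most $|Y|^{2k-1}e^{O(R^4)}$ such events involve a given argument, or a given value, of a given permutation. So the events sharing an argument or a value with a given event have total probability $e^{O(R^4)}/|Y|=o(1)$.

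The lopsided local lemma for permutations \cite{HS} says that all the events can be avoided when these totals are at most $1/4$. Finally, relabel $Y$ to return $\cG_0$ to its place.
\end{proof}

A \emph{link} is an ordered pair of distinct points together with a color in which they are connected. Its length is their distance in that color. A \emph{chain} is a sequence of consecutive links in which adjacent links have different colors. Any walk reduces to a chain of no greater length.

\emph{Two points are joined by at most one chain of length at most $15n$.} Otherwise cancel the common initial links of two such chains, and merge the next two links if they have the same color. This gives a nonempty closed chain. Realize its links by shortest paths. The first repeated vertex then produces a forbidden cycle.

Let $F$ be the free product of groups of order two generated by the elements of $\cU$. The \emph{word} of a chain is its sequence of nonzero colors. We write $\langle y,y'\rangle\in F$ for the value of the word of the chain of length at most $15n$ from $y$ to $y'$, when there is one.

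\subsection{The action}
Label each $v\in\cA$ by the translation by a uniformly random $e_v\in E$. Label each $u\in\cU$ by a copy $\sigma_u$ of $\sigma$ built on $\cG_u$. Make all these choices independently, and give the other elements of $\cW_X$ the trivial label. Labels of $r$-close elements commute, so this is a labelling. Let $\alpha$ be its cocycle and put
$$Z=Y^X,\qquad(\gamma z)(\gamma x)=\alpha(\gamma,x)z(x).$$
Let $\varphi(\gamma,x)\in F$ be the cocycle obtained by labelling each $u\in\cU$ by itself and everything else trivially.

We first check part (2) of Proposition \ref{prop:Z}. Let $k\in K$ with $|k|\le r$. If $k\in K'$, then $\alpha(k,x)$ is a product of commuting involutions, each occurring an even number of times. So $k$ acts trivially on $Z$. If $k\notin K'$, then $\alpha(k,x_*)$ is a nonzero translation with probability at least $1-1/\beta$, and in that case $k$ has no fixed point.

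The group $A_i$ acts freely on $X$, so a point of $Z$ fixed by $A_i$ can be prescribed freely on orbit representatives. Choose such points $z_i$ uniformly and independently. If $|\gamma|\le r_2$, and either $i\ne j$ or $\gamma\notin KA_i$, then $\gamma z_i=z_j$ has probability at most $1/|Y|$. Thus (2) holds with probability $1-o(1)$.

For part (1), expand $\ell^2(Z)=\bigotimes_{x\in X}(\C\oplus\ell^2_0(Y))$. The functions of mean zero embed in the sum, over $1\le t\le|X|$, of the representations $\pi_t$ on
$$\ell^2(X^{(t)})\otimes\ell^2_0(Y)^{\otimes t}\subset\ell^2((X\times Y)^t).$$
Here $X^{(t)}$ is the set of tuples of distinct points. We call the $t$ coordinates \emph{particles}. Let $q$ be the least multiple of $DR$ exceeding $t\nu^{21}$. We will prove, uniformly in $t$, that
\begin{equation}\label{eq:trace}
\mathbb E\operatorname{tr}\pi_t(b)^{2q}\le\dim(V\otimes\pi_t)\,\rho_3^{2q}.
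\end{equation}
The dimension is $e^{O(t\nu^{20})}$. Markov's inequality and a sum over $t$ then show that, with probability $1-o(1)$, we have $\|\pi_t(b)\|\le\rho_4$ for all $t$. This proves the proposition.

We condition on some of the variables and keep the others random. Let $U$ be the representation on square integrable functions of the random variables, with values in $\ell^2(X^{(t)}\times Y^t)$, in which $\gamma$ acts pointwise. The trace in \eqref{eq:trace} has expectation $\sum\|U(b)^q\xi\|^2$, where $\xi$ runs over an orthonormal basis of the constant functions with values in the space of $V\otimes\pi_t$.

We use the orthogonal decomposition $L^2=\bigoplus_SL^2_S$. Here $L^2_S$ consists of the functions which depend only on the variables in $S$ and have mean zero in each of them. A generator adds at most $3C_0t$ variables to $S$. So only sets with
\begin{equation}\label{eq:S}
|S|=O(t^2\nu^{21})
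\end{equation}
occur, and we consider only these.

The following observation is used twice. Suppose the states of a unitary representation carry the positions in $X$ of at most $2T$ distinct particles, and that $\Gamma$ moves these positions in the natural way.
\begin{itemize}
\item[$(*)$] If $b^L$ has norm at most $\rho_1^L$ on the span of the spread states that occur, then $b^D$ has norm at most $\rho_2^D$ on the span of all states that occur.
\end{itemize}
Indeed, suppose two particles start within distance $5D$. An element $h\in\bG^\times$ with $|h|\le5D$ taking one to the other is then a landmark. The lists consist of all such $h$ with $|h|\le7D$, and have size at most $4T^2$. All other states stay spread for $D$ steps. So the norm is at most $4T^2\rho_0^D+\rho_1^D\le\rho_2^D$.

\medskip\noindent\emph{Case (1): $t\le T$.}
Condition on the $\sigma_u$ and keep the $e_v$ random. Restrict $U$ to functions with values in the space of $\pi_t$. The states are the pairs $z=(x,S)$ with $x\in X^{(t)}$ and $S\subset\cA$. Let $x$ be spread and $|\gamma|\le L$.

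First consider the pairs $(\gamma,x)$ for which $[w,x_1]\notin\cA$ for some $w\in W(\gamma)$. By \eqref{eq:vis} there is $w'\in\bW$ with $[w',x_1]\in\cU$ and $|w'|\le r'-L$. This is a landmark, since by Lemma \ref{lem:U}(1) the list of such walls with $|w'|\le r'$ has at most one element. These pairs contribute at most $\rho_0^L$.

For the remaining pairs put $d_z(w)=\min\{|w|,D\}$ if $[w,x_1]\in S$, and $d_z(w)=D$ otherwise. Condition (M1) follows from \eqref{eq:S}. Since $x$ is spread, \eqref{eq:vis} shows that a variable $[w,x_1]$ with $|w|\le D+L$ occurs in $U(\gamma)$ exactly once if $w\in W(\gamma)$, and not at all otherwise. This gives (M2).

For $w\in W(\gamma)$, compressing $U(\gamma)$ to the states with $[w,x_1]\notin S$ replaces one translation by its mean. The compression therefore has norm at most $\beta^{-1/3}$. Subtracting these compressions one after another changes $U(\gamma)$ by at most $2^{C_0L}\beta^{-1/3}$, and makes (M3) true. By Lemma \ref{lem:marks}, $U(b)^L$ has norm at most $\rho_0^L+2CL\rho_0^L+o(1)\le\rho_1^L$ on spread states. Now $(*)$ gives \eqref{eq:trace}.

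\medskip\noindent\emph{Case (2): $t>T$.}
We first describe the set $\Omega$ in which the landmarks will lie. A point of $\Omega$ consists of $x\in X^{(t)}$ and, for each $j\le T$, a pair $(j',h_j)$. Here $h_j\in F$, and the \emph{partner} $j'$ lies in $\{0,\dots,t\}\setminus\{j\}$. An element $\gamma$ moves $x$, preserves partners, and acts by
$$h_j\mapsto\varphi(\gamma,x_j)\,h_j\,\varphi(\gamma,x_{j'})^{-1},$$
where the last factor is omitted if $j'=0$.

\smallskip\noindent\emph{Claim: $\rho(\Omega)\le\rho_2$.}
Fix the partners. By (R1) we may forget all particles except the first $T$ and their partners. For a state $z$ let $d_z(w)$ be the least of the following numbers:
\begin{itemize}
\item $D$;
\item $|w|$, if $w$ is uncovered;
\item $|w|+i$, if for some $j\le T$ the $i$th letter of the reduced word $h_j$ is $[w,x_j]$.
\end{itemize}
Consider transitions between spread states, with $|\gamma|\le L$; only these are used in $(*)$. Lemma \ref{lem:U}(3) gives (M1). By Lemma \ref{lem:U}(1), $h_j$ is multiplied by at most one letter on each side. Let $|w|\le D+L$. By \eqref{eq:vis}, $[w,x_j]$ is never the letter on the right, and is the letter on the left only if $w\in W(\gamma)$. This gives (M2). If $w\in W(\gamma)$ and $[w,x_j]\in\cU$, this letter begins either the old or the new $h_j$, which gives (M3). The claim follows from Lemma \ref{lem:marks} and $(*)$, with $b=a$.

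\smallskip
Now condition on the $e_v$ and keep the variables of the $\sigma_u$ random. The states are the triples $z=(x,y,S)$ with $y\in Y^t$. For $j\le T$, the $j$th list of $z$ consists of:
\begin{itemize}
\item the pair $(0,1)$;
\item the pairs $(0,\langle y_j,y^*\rangle)$ and $(0,\langle y_j,y^*\rangle u)$, when defined, for each variable in $S$, where $u$ is its color and $y^*$ is a chosen point of its block;
\item the pairs $(j',h)$ with $j'\ne0,j$, where $h$ is obtained by deleting at most two letters from the word of a chain of length at most $15n$ from $y_j$ to $y_{j'}$.
\end{itemize}
The product of these lists, together with $x$, is a list in $\Omega$. By \eqref{eq:S} and uniqueness of chains it has $e^{O(\nu T)}=e^{o(R)}$ elements.

Fix $|\gamma|\le R$ and $j\le T$. Write the product defining $\alpha(\gamma,x_j)$ in reduced form $\tau_ku_k\cdots\tau_1u_1\tau_0$ in the free product $Y*F$, with $\tau_i\in Y$ possibly zero and $u_i\in\cU$. A \emph{trajectory} of the particle starts at $y_j$ and follows these letters. Each $\tau_i$ translates the point, and each $u_i$ moves it to a different point within distance $3$ in $\cG_{u_i}$. Every trajectory is a chain of length at most $3n$. The entries of $U(\gamma)$ are sums, over tuples of trajectories, of products of indicators $\one[\sigma_u\tilde y=\tilde y']$. We choose the $j$th coordinate of a candidate landmark for $(\gamma,z)$ by one of two rules.

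\smallskip
(a) \emph{Some other $y_{j'}$ is within distance $7n$ of $y_j$ in the multigraph.} Take the least such $j'$ and choose $(j',\langle y_j,y_{j'}\rangle)$. We show that its $\gamma$-translate is in the $j$th list of every $z'$ with $z\to_\gamma z'$.

Fix values of the variables which produce the transition. Apply the letters one at a time at the two ends of the chain from $y_j$ to $y_{j'}$. Its length stays at most $13n$. Call a link of color $u$ \emph{true} if $\sigma_u$ exchanges its endpoints, and \emph{false} otherwise. A letter $u$ adds a true link, removes a true link, or replaces a false end link by another false link. In the first two cases the word changes just as the element of $F$ does. In the third case the word is unchanged, and we switch whether that link's letter is deleted. False links are never removed, so only the first and the last of them can be affected. Translations do not change the word. Hence at most two letters are deleted.

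\smallskip
(b) \emph{There is no such $j'$.} Put $\omega_i=u_1\cdots u_i$. Choose $(0,\omega_i)$, where $i\ge0$ is maximal such that this pair is in the $j$th list of $z$. Its translate is $(0,u_k\cdots u_{i+1})$, which is in every $j$th list if $i=k$.

Suppose $i<k$ and the translate is not in the $j$th list of $z'=(\gamma x,y',S')$. Take any tuple of trajectories from $y$ to $y'$, and consider the variables on which the indicator of the letter $u_{i+1}$ of particle $j$ depends.
\begin{itemize}
\item None of them is in $S$, since otherwise $(0,\omega_{i+1})$ would be listed for $z$.
\item None is in $S'$, since otherwise the reversed trajectory would show that the translate is listed for $z'$.
\item None occurs in another indicator of particle $j$, by uniqueness of chains.
\item None occurs for another particle, because those start more than $7n$ away.
\end{itemize}
So in the block from $z$ to $z'$ this indicator may be replaced by its expectation.

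\smallskip
Fix $\gamma$ and $x$. Let $P_\omega$ be the projection onto the states whose candidate is $\omega$, and let $Q$ be the projection onto the states whose $j$th list omits the $j$th coordinate of $\gamma\omega$. We have shown that $QU(\gamma)P_\omega$ is either zero or equal to $Q\widetilde UP_\omega$, where $\widetilde U$ is obtained from $U(\gamma)$ by replacing one factor $\sigma_u$ of particle $j$ by $\mathbb E\sigma_u$. Let $J^{(j)}$ denote $J$ acting on particle $j$. By \eqref{eq:mean}, $\|\widetilde U(1-J^{(j)})\|\le\beta^{-1/3}$.

With $S$ and the other particles fixed, the candidate is the same for all $y_j$ outside a set of size $e^{O(R^3)}$. This set consists of the points within distance $15n$ of another particle or of a block of $S$. Hence
$$\|J^{(j)}P_\omega(1-J^{(j)})\|\le\big(e^{O(R^3)}/|Y|\big)^{1/2}\le\beta^{-1/3}.$$
If $\xi$ takes values in the space of $V\otimes\pi_t$, then $J^{(j)}\xi=0$, and so $\|QU(\gamma)P_\omega\xi\|\le2\beta^{-1/3}\|\xi\|$.

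For given $\gamma$ and $x$ there are $e^{O(\nu RT)}=e^{o(R^2)}$ possible candidates, and different $x$ give orthogonal blocks. Summing over $j$, $\omega$ and $\gamma$, the transitions for which the candidate fails contribute at most $e^{o(R^2)}\beta^{-1/3}\|\xi\|$ to $U(b)^R\xi$.

For the other transitions, let $P'_\omega\ge P_\omega$ be the projection onto the states whose list contains $\omega$. As in Lemma \ref{lem:land}, they contribute to $|\langle U(b)^R\xi,\eta\rangle|$ at most
$$\sum_{\gamma,\omega}a^R(\gamma)\|P'_\omega\xi\|\,\|P'_{\gamma\omega}\eta\|\le e^{o(R)}\rho(\Omega)^R\|\xi\|\|\eta\|.$$
By the claim, $\|U(b)^R\xi\|\le\rho_3^R\|\xi\|$. Iterating gives \eqref{eq:trace}, and Proposition \ref{prop:Z} is proved. \qed

\section{Finitely generated subgroups}

From now on $\Gamma$ is a lattice in $\PSL_2(\C)$. It is hyperbolic relative to its cusp groups, and its geometrically finite subgroups are relatively quasiconvex. The cusp groups are virtually abelian, so all their subgroups are separable. We need two further known results.

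\begin{thm}[Kahn--Markovic \cite{KM}, Kahn--Wright \cite{KW}]\label{thm:KM}
Let $\kappa>1$. For any two planes at positive distance in $\Hy$, some closed $\kappa$-quasi-Fuchsian surface subgroup of $\Gamma$ has its limit circle between their boundaries.
\end{thm}

\begin{thm}[Bergeron--Wise \cite{BW}, Einstein--Groves \cite{EG}, Groves--Manning \cite{GM2}]\label{thm:cube}
For each $\kappa>1$ there are finitely many of the subgroups in Theorem \ref{thm:KM} such that $\Gamma$ acts cocompactly on the dual CAT(0) cube complex $\cC$, and every cell stabilizer is finite or has finite index in a cusp group. Wall stabilizers are commensurable with conjugates of these subgroups. The quotient of $\cC$ by the kernel of a deep filling of the cusp groups is a CAT(0) cube complex, on which the filled group acts properly and cocompactly.
\end{thm}

In the cusped case this is \cite[Theorem 2.6 and Proposition 2.3]{EG}.

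\begin{mainagain}
Let $\Gamma$ be a lattice in $\PSL_2(\C)$ and let $\Delta<\Gamma$ be finitely generated and of infinite index. Then there are finite index subgroups $\Gamma_i$ converging to $\Delta$ such that $\lambda_j^{\new}(\Gamma_i)\to\lambda_j(\Delta)$ for every $j\ge1$.
\end{mainagain}

\begin{proof}
Let $\Gamma_i$ be any sequence converging to $\Delta$. Each compact subset of $\Delta\bs\Hy$ embeds in $\Gamma_i\bs\Hy$ for large $i$. Transplant a $j$-dimensional space of compactly supported test functions. Its projection to the functions lifted from $\Gamma\bs\Hy$ has norm $O([\Gamma:\Gamma_i]^{-1/2})$, and removing this projection does not increase energy. Hence
\begin{equation}\label{eq:upper}
\limsup\lambda_j^{\new}(\Gamma_i)\le\lambda_j(\Delta).
\end{equation}

\smallskip\noindent\emph{Case (1): $\Delta$ is geometrically finite.}
Here $\lambda_j(\Delta)\le1$ for all $j$ \cite{LP}. Fix $1<s_0<s_1<2$ and put $\lambda_*=s_1(2-s_1)$. We will find a sequence converging to $\Delta$ with
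\begin{equation}\label{eq:lower}
\liminf\lambda_j^{\new}(\Gamma_i)\ge\min\{\lambda_j(\Delta),\lambda_*\}\qquad\text{for all }j.
\end{equation}
The theorem then follows by letting $s_1\to1$ and taking a diagonal sequence.

Put $\epsilon=(1-\lambda_*)/2$. Choose functions on $\Gamma\bs\Hy$ with $\psi_0^2+\psi_1^2=1$ and $|\nabla\psi_0|^2+|\nabla\psi_1|^2\le\epsilon$, where $\psi_0$ has compact support and $\psi_1$ is supported in the cusps. On any cover, a function supported over the cusps has Rayleigh quotient at least $1$. Therefore a unit vector $f$ of energy at most $\lambda_*$ satisfies $\|\psi_1f\|^2\le\lambda_*+\epsilon$, that is,
\begin{equation}\label{eq:thick}
\|\psi_0f\|^2\ge\epsilon.
\end{equation}
Let $\cF$ be a fundamental polyhedron, let $\cF_0\subset\cF$ be the part over the support of $\psi_0$, and let $\chi$ be the indicator of $\Gamma\cF_0$.

Let $M_r$ be the operator of integration over balls of radius $r$. It is a function of the Laplacian. At the spectral value $s(2-s)$, with $1\le s\le2$, its multiplier is
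$$\Phi_r(s)=4\pi\int_0^r\frac{\sinh((s-1)\tau)}{s-1}\sinh\tau\,d\tau.$$
This increases with $s$, and is comparable to $e^{sr}$ for fixed $s>1$. On $[1,\infty)$ the multiplier has modulus at most $\Phi_r(1)$.

Identify $L^2(H\bs\Hy)$ with $L^2(\cF)\otimes\ell^2(\Gamma/H)$. Then $\chi M_r\chi=\pi_{\Gamma/H}(b)$, where $b(\gamma)$ is the compact operator on $L^2(\cF_0)$ with kernel $\one[d(x,\gamma y)\le r]$. New functions correspond to functions of mean zero on $\Gamma/H$. Let $a(\gamma)=\operatorname{vol}\cF_0$ if $d(\cF_0,\gamma\cF_0)\le r$, and $a(\gamma)=0$ otherwise. Then $\|b(\gamma)\|\le a(\gamma)$. Put $\tilde r=r+2\operatorname{diam}\cF_0$. Compressing $M_{\tilde r}$ to $\one_{\cF_0}\otimes\ell^2(\Gamma/H)$ shows that
$$\rho(\Gamma/H)\le\Phi_{\tilde r}(s_0)\qquad\text{whenever }\lambda_1(H)\ge s_0(2-s_0).$$

The limit set of a $\kappa$-quasi-Fuchsian group has dimension at most $\kappa$, by H\"older continuity of quasiconformal maps. Take $\cC$ from Theorem \ref{thm:cube} with $\kappa=s_0$. By \cite{Su} the last estimate applies to the wall stabilizers. It also applies to cusp groups and to centralizers of nontrivial elements, which are amenable. Thus $\rho_0=2\Phi_{\tilde r}(s_0)$ exceeds $\rho(\cW)$, $\rho(\Gamma^\times)$ and every $\rho(\Gamma/P)$. Since $s_0<s_1$, we can fix $r$ so that
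\begin{equation}\label{eq:r}
\epsilon^2\Phi_r(s_1)>5\rho_0+\Phi_r(1).
\end{equation}

Let $B\subset\Gamma/\Delta$ be given by Lemma \ref{lem:fill}(1). By that lemma and Theorem \ref{thm:cube}, deep fillings of $\Gamma$ satisfy the hypotheses of Proposition \ref{prop:main}, for the images of $\Delta$, $B$, $a$ and $b$. (If $\Gamma$ is uniform, no filling is made.) Choose fillings in which larger and larger balls of $\Gamma/\Delta$ inject, apply the proposition, and pull back. We obtain $\Gamma_i$ converging to $\Delta$ for which the conclusion of Proposition \ref{prop:main} holds with the fixed set $B$.

Let $f_i$ be a unit vector in the span of the new eigenfunctions of $\Gamma_i\bs\Hy$ with eigenvalue at most $\lambda_*$. The operator $M_r+\Phi_r(1)$ is positive, and is at least $\Phi_r(s_1)$ on this invariant subspace. By \eqref{eq:thick},
$$\langle(M_r+\Phi_r(1))\chi f_i,\chi f_i\rangle\ge\Phi_r(s_1)\,|\langle\chi f_i,f_i\rangle|^2\ge\epsilon^2\Phi_r(s_1).$$
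Suppose the coordinates of $\chi f_i$ at $B$ tended to zero along a subsequence. Then $\chi f_i$ would be within $o(1)$ of a mean zero function vanishing on $B$. The left side would be at most $5\rho_0+\Phi_r(1)+o(1)$, contradicting \eqref{eq:r}. So the $f_i$ keep a definite amount of mass on a fixed compact subset of $\Delta\bs\Hy$.

Now suppose that $\lambda_j^{\new}(\Gamma_i)\to\lambda<\lambda_*$ along a subsequence. The spectrum below $1$ is discrete, so there are $j$ orthonormal new eigenfunctions with eigenvalues at most $\lambda+o(1)$. By elliptic regularity we may assume that they converge on compact sets. Their limits are square integrable functions on $\Delta\bs\Hy$ which satisfy eigenvalue equations with eigenvalues at most $\lambda$. Applying the previous paragraph to each unit linear combination shows that the limits are linearly independent. Hence $\lambda_j(\Delta)\le\lambda$, which proves \eqref{eq:lower}.

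\smallskip\noindent\emph{Case (2): $\Delta$ is geometrically infinite.}
By tameness and the covering theorem, $\Delta$ has a finite index subgroup $\Delta_0$ such that a semidirect product $\Delta_0\rtimes\Z$ has finite index in $\Gamma$, and $\Delta$ is closed in the pro-finite topology \cite[Section 3]{GSS}. So some sequence $\Gamma_i$ converges to $\Delta$.

Since $\Delta_0\bs\Hy$ is an infinite cyclic cover of a finite volume orbifold, $0$ lies in its spectrum, and hence in that of $\Delta\bs\Hy$. It is not an eigenvalue, because the volume is infinite. So $\lambda_j(\Delta)=0$ for all $j$, and \eqref{eq:upper} finishes the proof.
\end{proof}

\begin{remark}
The bound in Proposition \ref{prop:main} involves the walls. It is sharp enough for the Laplacian in dimension three because nearly geodesic surfaces have critical exponent close to $1$, the threshold for eigenvalues below the spectrum of $\Hy$. We do not prove that the representations on mean zero functions on $\Gamma/\Gamma_i$ converge strongly to $\ell^2(\Gamma/\Delta)$, which would require control of every element of the group algebra.
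\end{remark}

\end{document}
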